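\documentclass[11pt]{amsart}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Slow Growth and Discreteness in Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Trofimov proved that the automorphism group of a vertex-transitive graph of polynomial growth is discrete modulo a compact normal subgroup. His conjecture that subexponential growth suffices was disproved by Cornulier. We first prove that the conclusion holds unless the graph grows at least as fast as $\exp(c\sqrt n)$, which is the threshold in Grigorchuk's Gap Conjecture. It follows that every graph below this threshold is quasi-isometric to a Cayley graph, and that the Gap Conjecture for vertex-transitive graphs is equivalent to the Gap Conjecture for groups. It also follows that, in a finitely generated group below the threshold, every commensurated subgroup is commensurate with a normal subgroup. We then prove a version that assumes a stretched-exponential bound at just one scale. This version applies to finite coset graphs whose diameter is only polylogarithmic in their size.
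\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Gromov's theorem \cite{Gromov} says that a finitely generated group of polynomial growth is virtually nilpotent. For soluble groups this goes back to Milnor and Wolf \cite{Milnor,Wolf}, and the proof has two halves: Milnor's half shows that the group is polycyclic, and Wolf's half deals with polycyclic groups. Guo and Tointon \cite{GT} proposed an analogue of Gromov's theorem in which balls are replaced by finite coset spaces, and proved the analogue of Wolf's half. Guo \cite{Guo} then proved the analogue of Milnor's half, using the structure theory of soluble groups.

Two basic groups that Milnor's half has to exclude are $\mathrm{BS}(1,k)$ and $(\Z/p\Z)\wr\Z$, both of which are treated in \cite{Guo}. In each of them the obstruction can be seen in a single coset space. The subgroup $\Z\le\Z[1/k]$ of the first group, and the group of lamps on a half-line in the second, are \emph{commensurated}, meaning commensurate with all their conjugates, but neither is commensurate with a normal subgroup. The coset space is then a locally finite graph with a non-discrete automorphism group. In this paper we show that slow growth rules out this obstruction in every group, with no algebraic hypothesis at all.

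We begin with some definitions. By a \emph{transitive graph} we mean a connected, locally finite, vertex-transitive graph $\Gamma$. We write $\gamma(n)$ for the number of vertices in a ball of radius $n$, and we give $\Aut(\Gamma)$ the topology of pointwise convergence. We write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some constant $C$, and $f\prec g$ if $f\preceq g$ but not $g\preceq f$. We say that $\Gamma$ has \emph{slow growth} if
\begin{equation}\label{eq:slow}
\liminf_{n\to\infty}\frac{\log\gamma(n)}{\sqrt n}=0 .
\end{equation}
Thus $\Gamma$ fails to have slow growth exactly when $\gamma(n)\ge\exp(c\sqrt n)$ for some $c>0$ and all $n$. In particular, $\gamma\prec\exp(\sqrt n)$ implies slow growth. We use the same terms for finitely generated groups, and for compactly generated locally compact groups, where $\gamma(n)$ is the Haar measure of the $n$-th power of a compact symmetric generating neighbourhood of the identity. The threshold comes from the following conjecture.

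\begin{conjecture}[{Gap Conjecture \cite{GrigICM}}]\label{conj:gap}
A finitely generated group with $\gamma\prec\exp(\sqrt n)$ is virtually nilpotent.
\end{conjecture}

The conjecture holds for residually nilpotent groups \cite{GrigHP,LM}. With a smaller exponent it holds for residually soluble groups \cite{Wilson,EM} and for groups acting faithfully on rooted trees of bounded degree \cite{EMST}. A weakened form is reduced to virtual indicability in \cite{BTY}. For arbitrary groups, the lower bounds in the literature are only quasi-polynomial; see \cite{ST,Gupta}.

For general transitive graphs there is a further difficulty, since vertex stabilisers may be infinite. Call $\Gamma$ \emph{almost discrete} if $\Aut(\Gamma)$ has a compact open normal subgroup. The orbits of such a subgroup are finite blocks of imprimitivity, and the group induced on the set of blocks has finite point stabilisers.

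\begin{thm}[{Trofimov \cite{Trofimov}}]\label{thm:trofimov}
A transitive graph of polynomial growth is almost discrete.
\end{thm}

This is the step that carries Gromov's theorem from Cayley graphs to transitive graphs. The proofs known to us \cite{Trofimov,Losert,TT} pass through Gromov's argument or the structure theory of approximate groups \cite{BGT}, and so are confined to the range in which those apply. Trofimov conjectured that subexponential growth suffices, and Cornulier \cite{Cornulier} found counterexamples of intermediate growth. Our first main theorem shows that Trofimov's conjecture is true in the whole range of Conjecture~\ref{conj:gap}.

\begin{thm}\label{thm:main}
A transitive graph of slow growth is almost discrete. Equivalently, if $\Aut(\Gamma)$ has no compact open normal subgroup, then there is $c>0$ such that $\gamma(n)\ge\exp(c\sqrt n)$ for all $n$.
\end{thm}

Woess \cite{Woess} asked whether every transitive graph is quasi-isometric to a Cayley graph. The answer is negative in general \cite{EFW}, but it is positive under \eqref{eq:slow}.

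\begin{cor}\label{cor:cayley}
Every transitive graph of slow growth is quasi-isometric to a Cayley graph. Conjecture~\ref{conj:gap} is equivalent to the statement that every transitive graph with $\gamma\prec\exp(\sqrt n)$ has polynomial growth.
\end{cor}

The next corollary is due to Losert \cite{Losert} in the case of polynomial growth.

\begin{cor}\label{cor:lc}
A compactly generated locally compact group of slow growth has a compact normal subgroup whose quotient is a Lie group, not necessarily connected. Every non-discrete, topologically simple, compactly generated, totally disconnected locally compact group satisfies $\gamma\succeq\exp(\sqrt n)$.
\end{cor}

For finitely generated groups we obtain the statement about coset spaces promised above. Here a group is \emph{just-infinite} if it is infinite and all its proper quotients are finite, so infinite simple groups are included.

\begin{cor}\label{cor:comm}
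In a finitely generated group of slow growth, every commensurated subgroup is commensurate with a normal subgroup. In particular, Conjecture~\ref{conj:gap} holds for every just-infinite group that has an infinite commensurated subgroup of infinite index.
\end{cor}

Our second main theorem needs information about only one ball, at the cost of a smaller exponent.

\begin{thm}\label{thm:finitary}
There is an absolute constant $C\in\mathbb N$ with the following property. Let $\Gamma$ be a transitive graph of degree $\Delta$, and suppose that
\[
\gamma(Ch^{10})\le e^{h}
\]
for some positive integer $h\ge\Delta^3$. Then $\Aut(\Gamma)$ has a compact open normal subgroup $N$ whose orbits have diameter at most $6Ch^{10}$, and the group induced on the set of $N$-orbits has point stabilisers of order at most $\exp(Ch^4)$.
\end{thm}

Tessera and Tointon \cite{TT} proved a one-scale form of Theorem~\ref{thm:trofimov}. Their conclusion is stronger, since it includes virtual nilpotence, but their hypothesis is polynomial. For a finite graph on $n$ vertices their theory applies when the diameter is at least $n^{\alpha}$, which is the almost flat regime of \cite{GT,Guo}. Taking $h=\lceil\log n\rceil$ in Theorem~\ref{thm:finitary} gives a statement that has content once the diameter exceeds a power of $\log n$.

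\begin{cor}\label{cor:finite}
Let $\Gamma$ be a finite transitive graph on $n\ge3$ vertices, of degree at most $(\log n)^{1/3}$. Then $\Aut(\Gamma)$ has a system of blocks of diameter $O((\log n)^{10})$ on which it induces a group of order at most $\exp(O((\log n)^4))$.
\end{cor}

We do not prove Conjecture~\ref{conj:gap} itself, even for residually finite groups. What we prove is that any counterexample among transitive graphs comes from a counterexample among finitely generated groups.

The proofs of the two main theorems use neither Gromov's theorem nor the classification of finite simple groups. To each vertex $y$ we attach a canonical open subgroup $V_y$ of its stabiliser, chosen to balance the index of $V_y$ against the size of the $V_y$-orbit of a random distant vertex. Under slow growth, the subgroups attached to nearby vertices have exactly the same orbit through most distant vertices. They therefore generate a compact group, and a counting argument shows that a bounded number of them already generate a normal one.

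Several ingredients come from elsewhere. The overall aim resembles the theorem of Schlichting and Bergman--Lenstra \cite{Schlichting,BL}, which produces a normal subgroup when the orbits of a point stabiliser are uniformly bounded. The family of subgroups $V_y$ is modelled on the Harder--Narasimhan filtration \cite{HN}. Lemma~\ref{lem:fibring} is a version for group actions of the entropic fibring inequality used in \cite{GGMT}. That such functionals are extremised by subgroups is known in the setting of Brascamp--Lieb inequalities on finite groups; see \cite{BJ}. The counting argument is Milnor's, in the form used in \cite{EM,EMST}.

The paper is organised as follows. Section~\ref{sec:prelim} collects basic facts about automorphism groups, weights and entropy. Section~\ref{sec:canonical} constructs the canonical subgroup, and Section~\ref{sec:moving} studies how it depends on the base vertex. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:finitary} in Section~\ref{sec:finitary}. Section~\ref{sec:apps} contains the proofs of Corollaries~\ref{cor:cayley}, \ref{cor:lc} and~\ref{cor:comm}.

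\section{Some group theory}\label{sec:prelim}

\subsection{The automorphism group}

Until the end of Section~\ref{sec:finitary}, $\Gamma$ is a transitive graph of degree $\Delta\ge1$ with metric $d$ and base vertex $o$, and $G=\Aut(\Gamma)$. The group $G$ is locally compact and second countable, and each vertex stabiliser $G_y$ is open and profinite. An open subgroup of $G$ is closed, so it is compact as soon as it has one finite orbit. We fix a left Haar measure $\vol$ on $G$, and we do not assume that $G$ is unimodular.

Write $|g|=d(o,go)$, so that $|gg'|\le|g|+|g'|$. The elements with $|g|\le1$ form a symmetric generating set of $G$. If $g$ fixes $y$, then $|g|\le2d(o,y)$.

Let $K_y$ be the subgroup that fixes $y$ and each neighbour of $y$, and put
\[
b=\log(\Delta!).
\]
Note that $\Delta(b+1)\le\Delta^3$.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item $K_y$ is an open normal subgroup of $G_y$ of index at most $e^b$.
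\item If $y$ and $z$ are adjacent, then $K_y$ and $K_z$ fix both $y$ and $z$. The subgroup $K_y\cap K_z$ is normal in each of $K_y$ and $K_z$, with index at most $e^b$.
\item If $N$ is a compact open normal subgroup of $G$, then all $N$-orbits have the same finite diameter. The group induced by $G$ on the set of $N$-orbits has point stabilisers of order at most $[G_o:G_o\cap N]$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $K_y$ is the kernel of the action of $G_y$ on the neighbours of $y$, which gives (i). If $y$ and $z$ are adjacent then $K_y\le G_z$ and $K_z\le G_y$, so (ii) follows from (i). For (iii), $G$ permutes the $N$-orbits transitively, $N$ acts trivially on them, and the stabiliser of $No$ is $G_oN$.
\end{proof}

\subsection{Exponential weights}

Let $R\ge1$ be an integer and let $h\ge1$ satisfy $\gamma(R)\le e^h$. Put
\begin{equation}\label{eq:mu}
\lambda=\frac{2h}{R},\qquad \mu_y(x)=\frac1Z\,e^{-\lambda d(y,x)},\qquad Z=\sum_x e^{-\lambda d(o,x)} .
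\end{equation}

\begin{lem}\label{lem:weights}
Each $\mu_y$ is a probability measure on the vertices with finite first moment, and $\mu_{gy}(gx)=\mu_y(x)$ for $g\in G$. Moreover:
\begin{enumerate}[(i)]
\item $\mu_y\le e^{\lambda d(y,z)}\mu_z$ for all vertices $y,z$;
\item $\mu_o\{x: d(o,x)<3R\}>3/4$;
\item $\sum_x\mu_o(x)\log\gamma(d(o,x)+R)\le4h$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D(x)=\lfloor d(o,x)/R\rfloor$. By transitivity $\gamma$ is submultiplicative, so at most $e^{h(i+1)}$ vertices have $D(x)=i$. Their total contribution to $Z$ is at most $e^{h(1-i)}$. Hence $1\le Z<\infty$, and for $j\ge1$ we have
\[
\mu_o\{D\ge j\}\le\sum_{i\ge j}e^{1-i}\le1.6\,e^{1-j}.
\]
Taking $j=3$ gives (ii). The mean of $D$ is at most $1+1.6\sum_{j\ge2}e^{1-j}<2$. Since $\log\gamma(d(o,x)+R)\le h(D(x)+2)$, this gives (iii). Part (i) is the triangle inequality.
\end{proof}

\subsection{Entropy}

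A random element $\xi$ of $G$ is \emph{smooth} if it has a locally constant, compactly supported density $p$ with respect to $\vol$. Its entropy is
\[
H(\xi)=-\int p\log p\;d\vol .
\]
The uniform distribution on a compact open subgroup $W$ is smooth, with entropy $\log\vol(W)$. For a random variable with finitely many values, such as the vertex $\xi x$, the symbol $H$ denotes Shannon entropy.

A smooth density is invariant on both sides under some compact open subgroup, so the integrals below are all finite sums. We freely use the chain rule, the fact that conditioning does not increase entropy, and the identity $H(g\xi)=H(\xi)$ for $g\in G$. In particular, if $\xi$ and $\zeta$ are independent and smooth, then $\xi\zeta$ is smooth and
\begin{equation}\label{eq:left}
H(\xi\zeta)\ge H(\xi\zeta\mid\xi)=H(\zeta).
\end{equation}

\subsection{A lemma of Milnor}

We need the counting argument of \cite{Milnor}, together with its entropy version.

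\begin{lem}\label{lem:milnor}
Let $M_0<M_1<\dots<M_J$ be open subgroups of $G$.
\begin{enumerate}[(i)]
\item If $g_i\in M_i\setminus M_{i-1}$, then the $2^J$ products $g_J^{\epsilon_J}\cdots g_1^{\epsilon_1}$ with $\epsilon_i\in\{0,1\}$ lie in distinct left cosets of $M_0$.
\item Let $W_i\le M_i$ be compact open subgroups with $W_i\not\le M_{i-1}$ for $i\ge1$. Let $\eta_0,\dots,\eta_J$ be independent, with $\eta_i$ uniform on $W_i$. Then
\[
H(\eta_J\cdots\eta_1\eta_0)\ge\log\vol(W_0)+J\log2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), suppose that two products lie in the same coset, and let $i$ be the largest index at which their exponents differ. Cancelling the common factors on the left gives $g_i\in M_{i-1}$, a contradiction.

For (ii), put $\zeta_i=\eta_i\cdots\eta_0$. Since $\zeta_{i-1}\in M_{i-1}$, the coset $\zeta_iM_{i-1}$ equals $\eta_iM_{i-1}$. It is uniformly distributed over $[W_i:W_i\cap M_{i-1}]\ge2$ values. Hence
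\[
H(\zeta_i)=H(\eta_iM_{i-1})+H(\zeta_i\mid\eta_iM_{i-1})\ge\log2+H(\zeta_i\mid\eta_i)=\log 2+H(\zeta_{i-1}).\qedhere
\]
\end{proof}

\section{A canonical open subgroup}\label{sec:canonical}

\subsection{The functional}

By a \emph{weight} we mean a function $\nu\ge0$ on the vertices such that $\sum_x\nu(x)(1+d(o,x))<\infty$. For a smooth random element $\xi$, define
\[
E_\nu(\xi)=\sum_x\nu(x)H(\xi x),\qquad \Phi_\nu(\xi)=E_\nu(\xi)-H(\xi).
\]
The sum converges, because $H(\xi x)\le\log\gamma(d(o,x)+\rho)$ whenever $|\xi|\le\rho$. Both quantities are unchanged when $\xi$ is replaced by $g\xi$ with $g\in G$. We identify a compact open subgroup $W$ with a uniform random element of $W$, so that
\[
\Phi_\nu(W)=\sum_x\nu(x)\log|Wx|-\log\vol(W).
\]

\begin{lem}[Fibring inequality]\label{lem:fibring}
Let $K$ be a compact open subgroup preserving the weight $\nu$. Let $\xi$ and $\eta$ be independent and smooth, with $\eta$ supported in $K$. Then
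\[
\Phi_\nu(\xi\eta)+\E\,\Phi_\nu(\eta\mid\xi\eta)\le\Phi_\nu(\xi)+\Phi_\nu(\eta),
\]
where the second term is the average of $\Phi_\nu$ over the conditional laws of $\eta$ given $\xi\eta$. These conditional laws are smooth and supported in $K$.
\end{lem}

\begin{proof}
Let $p$ and $q$ be the densities of $\xi$ and $\eta$. Given $\xi\eta=g$, the density of $\eta$ is proportional to $k\mapsto p(gk^{-1})q(k)$, which proves the last statement. The modular function is trivial on $K$, so $(g,k)\mapsto(gk,k)$ preserves the product measure on $G\times K$. Therefore
\begin{equation}\label{eq:fib1}
H(\xi\eta)+H(\eta\mid\xi\eta)=H(\xi)+H(\eta).
\end{equation}
For each vertex $x$ we have
\begin{align*}
H(\xi\eta x)+H(\eta x\mid\xi\eta)&\le H(\xi\eta x)+H(\eta x\mid\xi\eta x)\\
&=H(\eta x)+H(\xi\eta x\mid\eta x)
=H(\eta x)+\sum_z\mathbb P(\eta x=z)H(\xi z).
\end{align*}
Multiply by $\nu(x)$ and sum over $x$. Since $K$ preserves $\nu$, we have $\sum_x\nu(x)\mathbb P(\eta x=z)=\nu(z)$, so the right-hand side becomes $E_\nu(\eta)+E_\nu(\xi)$. Subtracting \eqref{eq:fib1} gives the result.
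\end{proof}

\subsection{Minimisers}

\begin{prop}\label{prop:min}
Let $K$ be a compact open subgroup preserving the weight $\nu$. The infimum of $\Phi_\nu$ over smooth random elements supported in $K$ is attained by an open subgroup of $K$. Among the open subgroups attaining it, there is one that contains all the others.
\end{prop}

\begin{proof}
Let $L$ be an open normal subgroup of $K$. Let $\mathcal P_L$ be the set of laws on $K$ whose density is constant on the cosets of $L$; this is the simplex of probability measures on the finite group $K/L$. Since $H(\xi x)\le\log|Kx|$, dominated convergence shows that $\Phi_\nu$ is continuous on $\mathcal P_L$. The set $\mathcal M_L$ of its minimisers in $\mathcal P_L$ is therefore closed and non-empty, and it is invariant under left translation by $K$.

If $\xi$ and $\eta$ are independent with laws in $\mathcal M_L$, then the law of $\xi\eta$ and the conditional laws of $\eta$ lie in $\mathcal P_L$. Lemma~\ref{lem:fibring} then shows that $\mathcal M_L$ is closed under convolution. If a probability measure on a finite group charges the identity, its convolution powers converge to the uniform measure on the subgroup generated by its support. This gives the following statement.
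\begin{itemize}
\item[$(*)$] If the support of a member of $\mathcal M_L$ contains $1$, then the subgroup generated by that support belongs to $\mathcal M_L$.
\end{itemize}
After a left translation, $(*)$ shows that $\mathcal M_L$ contains a subgroup. Every smooth law on $K$ lies in some $\mathcal P_L$, so the infimum in the proposition equals the infimum over open subgroups.

We next show that it is attained. Let $(W_i)$ be a minimising sequence of open subgroups. Their indices in $K$ are bounded, since $\Phi_\nu(W)\ge-\log\vol(W)$. Let $L_1\ge L_2\ge\cdots$ be open normal subgroups of $K$ forming a base at the identity. By a diagonal argument we may assume that, for each $j$, the subgroup $W_iL_j$ is the same for all $i\ge j$. These subgroups decrease with $j$ and have bounded index, so they equal a fixed open subgroup $W$ for all large $j$. Then $W_i\le W$ for all large $i$. For each vertex $x$, the group $L_j$ fixes $x$ when $j$ is large, so $W_ix=Wx$ when $i$ is large. By dominated convergence, $\Phi_\nu(W)\le\lim_i\Phi_\nu(W_i)$.

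Finally, let $W$ and $W'$ be open subgroups attaining the infimum, and choose $L\le W\cap W'$. The convolution of their uniform laws lies in $\mathcal M_L$, so $\langle W,W'\rangle$ attains the infimum by $(*)$. Hence a minimising subgroup of least index contains all the others.
\end{proof}

We call an open subgroup attaining the infimum a \emph{minimiser for $(K,\nu)$}, and we denote the largest one by $V(K,\nu)$. Conjugation by $g\in G$ multiplies $\vol$ by a constant, so it carries minimisers for $(K,\nu)$ to minimisers for $(gKg^{-1},g_*\nu)$. Thus
\begin{equation}\label{eq:equiv}
gV(K,\nu)g^{-1}=V(gKg^{-1},g_*\nu).
\end{equation}
In particular, every element that normalises $K$ and preserves $\nu$ also normalises $V(K,\nu)$.

\begin{cor}\label{cor:absorb}
Let $W$ be a minimiser for $(K,\nu)$, and let $\xi$ be any smooth random element of $G$.
\begin{enumerate}[(i)]
\item If $\eta$ is uniform on $W$ and independent of $\xi$, then $\Phi_\nu(\xi\eta)\le\Phi_\nu(\xi)$.
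\item We have $\Phi_\nu(\xi)\ge\Phi_\nu(W)-H(\xi K)$, where $\xi K$ is the random left coset.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:fibring}, because $\E\,\Phi_\nu(\eta\mid\xi\eta)\ge\Phi_\nu(\eta)$. For (ii), we have $H(\xi x)\ge H(\xi x\mid\xi K)$ and $H(\xi)=H(\xi K)+H(\xi\mid\xi K)$. Hence $\Phi_\nu(\xi)\ge\E\,\Phi_\nu(\xi\mid\xi K)-H(\xi K)$. Each conditional law here is a left translate of a smooth law on $K$.
\end{proof}

\subsection{Monotonicity}

\begin{lem}\label{lem:mono}
Let $K'\le K$ be compact open subgroups preserving weights $\nu'$ and $\nu$ respectively, and suppose that $\nu'\ge\nu$ pointwise. Then $V(K',\nu')\le V(K,\nu)$.
\end{lem}

\begin{proof}
Put $V=V(K,\nu)$ and $W=V(K',\nu')$. As $V$ is normal in $K$, the product $VW$ is a subgroup. For a vertex $x$, the ratio $|VWx|/|Vx|$ is the number of $V$-orbits in $VWx$. Similarly, $|Wx|/|(V\cap W)x|$ is the number of $(V\cap W)$-orbits in $Wx$. Every $V$-orbit in $VWx$ contains one of the latter, so the first ratio is at most the second. Consequently
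\begin{align*}
E_\nu(VW)-E_\nu(V)&\le E_\nu(W)-E_\nu(V\cap W)\le E_{\nu'}(W)-E_{\nu'}(V\cap W)\\
&\le\log[W:V\cap W]=\log[VW:V],
\end{align*}
where the third inequality holds because $W$ is a minimiser for $(K',\nu')$. Thus $VW$ is a minimiser for $(K,\nu)$, and so $VW=V$.
\end{proof}

\section{Moving the base vertex}\label{sec:moving}

Throughout this section $R$, $h$, $\lambda$ and $\mu_y$ are as in \eqref{eq:mu}, and we assume that $\lambda\le1/2$.

\subsection{The subgroups attached to vertices}

For a vertex $y$ and a real number $s>0$, define
\[
V_y(s)=V(K_y,s\mu_y).
\]
By \eqref{eq:equiv} we have $gV_y(s)g^{-1}=V_{gy}(s)$ for all $g\in G$. By Lemma~\ref{lem:weights}(iii),
\begin{equation}\label{eq:Ebound}
0\le E_{\mu_o}(\xi)\le4h\qquad\text{whenever }|\xi|\le R .
\end{equation}

\begin{lem}\label{lem:V}
The following hold.
\begin{enumerate}[(i)]
\item $V_o(s)$ decreases as $s$ increases, and $\log[K_o:V_o(s)]\le4sh$.
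\item Suppose that $V_o(s)\le W\le K_o$ and $\mu_o\{x:Wx\ne V_o(s)x\}\le1/s$. Then $W=V_o(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $V=V_o(s)$. The first claim in (i) is Lemma~\ref{lem:mono}. The second follows from $\Phi_{s\mu_o}(V)\le\Phi_{s\mu_o}(K_o)$ and \eqref{eq:Ebound}. For (ii), we have $|Wx|\le[W:V]\,|Vx|$ for every $x$, so
\[
E_{s\mu_o}(W)-E_{s\mu_o}(V)\le s\cdot\frac1s\cdot\log[W:V].
\]
Hence $W$ is a minimiser, and $W\le V$.
\end{proof}

\subsection{Adjacent vertices}

We measure how far the orbits of neighbouring subgroups differ by
\[
\delta(s)=\sum_{y\sim o}\mu_o\{x:V_y(s)x\ne V_o(s)x\},
\]
where the sum is over the neighbours of $o$. This quantity depends on $s$ only through the subgroup $V_o(s)$. By Lemma~\ref{lem:V}(i) it is a step function on every bounded interval. The following estimate is the heart of the argument.

\begin{prop}\label{prop:edge}
For every $S>0$,
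\[
\int_0^S\delta(s)\,ds\le4\Delta\,(b+8\lambda Sh).
\]
\end{prop}

\begin{proof}
Fix a neighbour $y$ of $o$, and put
\[
K=K_o\cap K_y,\qquad W(s)=V(K,e^\lambda s\mu_o).
\]
Let $z\in\{o,y\}$. By Lemma~\ref{lem:weights}(i) we have $\mu_z\le e^\lambda\mu_o\le e^{2\lambda}\mu_z$, so Lemma~\ref{lem:mono} gives
\begin{equation}\label{eq:sandwich}
V(K,e^{2\lambda}s\mu_z)\le W(s)\le V_z(s).
\end{equation}
By Lemma~\ref{lem:basic}(ii), the group $K_z$ normalises $K$ and preserves $\mu_o$. Hence $W(s)$ is normal in $V_z(s)$. It follows that if $V_z(s)x\ne W(s)x$, then the first orbit is at least twice as large as the second. Put
\[
F(s)=E_{\mu_z}\big(V(K_z,s\mu_z)\big),\qquad F_*(s)=E_{\mu_z}\big(V(K,s\mu_z)\big).
\]
Both functions take values in $[0,4h]$. From \eqref{eq:sandwich} we obtain
\begin{equation}\label{eq:disc}
(\log2)\,\mu_z\{x:V_z(s)x\ne W(s)x\}\le F(s)-F_*(e^{2\lambda}s).
\end{equation}

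For $s\ge0$, let $\psi(s)$ and $\psi_*(s)$ be the minimum values of $\Phi_{s\mu_z}$ over the open subgroups of $K_z$ and of $K$ respectively. Each is a minimum of affine functions of $s$ with slopes in $[0,4h]$, so each is concave and Lipschitz. The slope of the affine function attaining the minimum at $s$ is $F(s)$ in the first case and $F_*(s)$ in the second. Hence $\psi'=F$ and $\psi_*'=F_*$ almost everywhere. Since $\psi(S)\le\psi_*(S)$ and $\psi_*(0)-\psi(0)=\log[K_z:K]\le b$, we have
\[
\int_0^S\big(F(s)-F_*(s)\big)\,ds\le b .
\]
A change of variable also gives
\[
\int_0^S\big(F_*(s)-F_*(e^{2\lambda}s)\big)\,ds\le(1-e^{-2\lambda})\int_0^SF_*(s)\,ds\le8\lambda Sh .
\]
So the right-hand side of \eqref{eq:disc} has integral at most $b+8\lambda Sh$ over $(0,S)$.

If $V_y(s)x\ne V_o(s)x$, then one of these two orbits differs from $W(s)x$. Since $\mu_o\le e^\lambda\mu_y$, the contribution of $y$ to the integral of $\delta$ is at most
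\[
\frac{1+e^\lambda}{\log2}\,(b+8\lambda Sh)\le4(b+8\lambda Sh).
\]
Summing over the $\Delta$ neighbours of $o$ completes the proof.
\end{proof}

\subsection{Common orbits}

\begin{lem}\label{lem:common}
Let $T$ be a connected subgraph of $\Gamma$ that contains $o$, has at most $k$ edges, and lies in the ball of radius $J$ about $o$, where $\lambda J\le1/2$. Let $M$ be generated by $V_o(s)$ together with some of the groups $V_y(s)$ with $y\in T$. Then
\[
\mu_o\{x:Mx\ne V_o(s)x\}\le2k\,\delta(s).
\]
In particular, $M$ is compact if $2k\delta(s)<1$.
\end{lem}

\begin{proof}
Let $\{y,z\}$ be an edge of $T$. By equivariance, the set of $x$ with $V_y(s)x\ne V_z(s)x$ has $\mu_y$-measure at most $\delta(s)$. Its $\mu_o$-measure is therefore at most $e^{\lambda J}\delta(s)\le2\delta(s)$. If $x$ lies in none of these sets, then $V_y(s)x=V_o(s)x$ for every $y\in T$. This finite set is then invariant under all the generators of $M$, so it equals $Mx$.
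\end{proof}

\section{Slow growth: conclusion of the proof}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Gamma$ has slow growth. We choose three parameters in turn. First, by \eqref{eq:slow} there is an integer $J\ge1$ such that
\begin{equation}\label{eq:J}
2^J>e^b\,\gamma\big(J(J+1)\big).
\end{equation}
Indeed, we may take $J=\lfloor\sqrt n\rfloor-1$ for a large $n$ at which $\log\gamma(n)/\sqrt n$ is small. Second, define $S$ by
\[
\log S=9\Delta(b+1)\gamma(J).
\]
Third, for an integer $R$ put $h=\max\{1,\log\gamma(R)\}$ and $\lambda=2h/R$. By \eqref{eq:slow}, the quantity $\lambda h=2h^2/R$ takes arbitrarily small values. Fix $R$ such that $8\lambda Sh\le1$ and $\lambda J\le1/2$.

By Proposition~\ref{prop:edge},
\[
\int_1^S\delta(s)\,ds\le4\Delta(b+1)<\frac{\log S}{2\gamma(J)}=\int_1^S\frac{ds}{2\gamma(J)s}.
\]
Hence there is some $s\in[1,S]$ with $2\gamma(J)\delta(s)<1/s$. Write $V_y=V_y(s)$, and define
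\[
N_r=\langle V_y: d(o,y)\le r\rangle\qquad(0\le r\le J).
\]
Apply Lemma~\ref{lem:common} to a spanning tree of the ball of radius $J$. It shows that $N_J$ is compact, and that $N_Jx=V_ox$ outside a set of $\mu_o$-measure less than $1/s$. The same is then true of the orbits of the intermediate group $N_J\cap K_o$. By Lemma~\ref{lem:V}(ii),
\begin{equation}\label{eq:exact}
N_J\cap K_o=V_o .
\end{equation}

Suppose for a contradiction that $N_0<N_1<\dots<N_J$. For each $1\le r\le J$, choose $g_r\notin N_{r-1}$ lying in some $V_y$ with $d(o,y)\le r$. Then $|g_r|\le2r$. By Lemma~\ref{lem:milnor}(i), the $2^J$ products $g_J^{\epsilon_J}\cdots g_1^{\epsilon_1}$ lie in distinct left cosets of $N_0=V_o$. They all belong to $N_J$, so by \eqref{eq:exact} they lie in distinct left cosets of $K_o$. Each of them moves $o$ by at most $J(J+1)$. But the elements that move $o$ by at most this distance form at most $e^b\gamma(J(J+1))$ left cosets of $K_o$, which contradicts \eqref{eq:J}.

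Therefore $N_r=N_{r+1}$ for some $r<J$. If $|g|\le1$, then $g$ maps the ball of radius $r$ about $o$ into the ball of radius $r+1$, and so $gN_rg^{-1}\le N_{r+1}=N_r$. Such elements form a symmetric generating set of $G$. Hence $N_r$ is a compact open normal subgroup of $G$.
\end{proof}

\begin{rem}
The exponent $1/2$ is used twice, at very different scales: once in \eqref{eq:J}, and once to make $\lambda h$ small. Cornulier's examples \cite{Cornulier} show that slow growth cannot be replaced by subexponential growth. We do not know whether the exponent $1/2$ can be increased.
\end{rem}

\section{Growth at a single scale}\label{sec:finitary}

The proof above takes $S$ exponentially large in order to obtain \eqref{eq:exact}, which is too expensive when only one scale is available. We now replace \eqref{eq:exact} by an entropy estimate that is accumulated over many values of $s$.

\begin{proof}[Proof of Theorem~\ref{thm:finitary}]
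Put
\[
J=30h,\qquad S=64hJ^2,\qquad R=500J^2S^2h^2 .
\]
Then $R=Ch^{10}$ for an absolute constant $C$, and we take this to be the constant in the theorem. By hypothesis $\gamma(R)\le e^h$. With $\lambda=2h/R$ we have
\begin{equation}\label{eq:params}
\lambda J\le\tfrac12,\qquad 8\lambda Sh\le1,\qquad 14J^2Sh\le R,\qquad 224\lambda J^2Sh^2\le\frac hS .
\end{equation}
Also $b\le\Delta(b+1)\le h$.

Call $s$ \emph{good} if $\delta(s)\le1/(4J^2)$. Proposition~\ref{prop:edge} gives $\int_0^S\delta\le4h$, so the values in $(0,S]$ that are not good have Lebesgue measure at most $16hJ^2=S/4$. Thus the good values in $[S/2,S]$ have measure at least $S/4$. Substituting $t=1/s$, we find that
\begin{equation}\label{eq:good}
\{t\in[1/S,2/S]: 1/t\text{ is good}\}\quad\text{has measure at least }\frac1{4S}.
\end{equation}

\smallskip\noindent\emph{Step 1: a chain of subgroups.}
Let $s\in[S/2,S]$ be good. We construct vertices $y_0=o,y_1,y_2,\dots$ with $d(o,y_i)\le i$, and we put
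\[
M_i=\langle V_{y_0}(s),\dots,V_{y_i}(s)\rangle .
\]
If $M_i$ is normal in $G$, we stop. Otherwise there are $g$ with $|g|\le1$ and $j\le i$ such that $V_{gy_j}(s)=gV_{y_j}(s)g^{-1}$ is not contained in $M_i$, and we set $y_{i+1}=gy_j$.

Suppose that the construction stops at some $i<J$, and put $N=M_i$. The union of geodesics from $o$ to $y_1,\dots,y_i$ has at most $J^2$ edges. By Lemma~\ref{lem:common}, we have $Nx=V_o(s)x$ outside a set of $\mu_o$-measure at most $1/2$. By Lemma~\ref{lem:weights}(ii), this holds for some $x$ with $d(o,x)<3R$. Since $V_o(s)$ fixes $o$, the orbit $Nx$ is finite and has diameter at most $6R$. So $N$ is a compact open normal subgroup. Moreover, Lemma~\ref{lem:V}(i) gives
\[
\log[G_o:G_o\cap N]\le\log[G_o:V_o(s)]\le b+4Sh\le Ch^4 .
\]
The theorem then follows from Lemma~\ref{lem:basic}(iii).

We may therefore assume that $M_0<M_1<\dots<M_J$ for every good $s\in[S/2,S]$. We will derive a contradiction.

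\smallskip\noindent\emph{Step 2: a long random product.}
For $t>0$ and smooth $\xi$, write
\[
P_t(\xi)=t\,\Phi_{\mu_o/t}(\xi)=E_{\mu_o}(\xi)-tH(\xi),\qquad p(t)=P_t\big(V_o(1/t)\big).
\]
By Lemma~\ref{lem:V}(i), the subgroup $V_o(1/t)$ increases with $t$, and it takes at most $1+4Sh/\log2\le7Sh$ values on $[1/S,2/S]$. Choose
\[
1/S=t_0<t_1<\dots<t_L=2/S,\qquad L\le7Sh,
\]
so that $V_o(1/t)$ is constant on each open interval $(t_{j-1},t_j)$. Let $V^j_y$ be the value of $V_y(1/t)$ on this interval. Call $j$ good if $1/t$ is good there. By continuity, $V^j_y$ is a minimiser for $(K_y,\mu_y/t)$ on the whole closed interval $[t_{j-1},t_j]$. In particular, $p(t)=P_t(V^j_o)$ on that interval.

If $j$ is good, take the vertices $y_0,\dots,y_J$ from Step~1 and put $\zeta_j=\eta_J\cdots\eta_1\eta_0$, where $\eta_i$ is uniform on $V^j_{y_i}$. If $j$ is not good, let $\zeta_j$ be uniform on $V_o^j$. Let $\xi_0$ be uniform on $V_o^1$, and define $\xi_j=\xi_{j-1}\zeta_j$. All the uniform factors are taken to be independent. By \eqref{eq:left} and Lemma~\ref{lem:milnor}(ii),
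\begin{equation}\label{eq:surplus}
H(\xi_j)-\log\vol(V_o^j)\ge
\begin{cases}J\log2&\text{if $j$ is good,}\\0&\text{otherwise.}\end{cases}
\end{equation}
We have $|\zeta_j|\le J(J+1)\le2J^2$. So every initial subproduct $\xi$ of the uniform factors satisfies $|\xi|\le14J^2Sh\le R$.

\smallskip\noindent\emph{Step 3: an upper bound.}
Suppose that $|\xi|\le R$ and $d(o,y)\le J$. Lemma~\ref{lem:weights}(i) and \eqref{eq:Ebound} give
\[
|E_{\mu_y}(\xi)-E_{\mu_o}(\xi)|\le(e^{\lambda J}-1)\,4h\le8\lambda Jh .
\]
Now let $\xi$ be an initial subproduct and let $\eta$ be the next factor, uniform on $V^j_y$ say. With $t=t_{j-1}$, Corollary~\ref{cor:absorb}(i) gives $\Phi_{\mu_y/t}(\xi\eta)\le\Phi_{\mu_y/t}(\xi)$. Multiplying by $t$ and replacing $\mu_y$ by $\mu_o$ on both sides, we get
\[
P_{t_{j-1}}(\xi\eta)\le P_{t_{j-1}}(\xi)+16\lambda Jh .
\]
Since $\zeta_j$ has at most $2J$ factors, it follows that
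\[
P_{t_{j-1}}(\xi_j)\le P_{t_{j-1}}(\xi_{j-1})+32\lambda J^2h .
\]
On $[t_{j-1},t_j]$, the function $t\mapsto P_t(\xi_j)-p(t)$ is affine, and its slope is minus the left-hand side of \eqref{eq:surplus}. Also $P_{t_0}(\xi_0)=p(t_0)$. Summing over $j$ and using \eqref{eq:params} and \eqref{eq:good}, we obtain
\begin{equation}\label{eq:upper}
P_{2/S}(\xi_L)-p(2/S)\le224\lambda J^2Sh^2-\frac{J\log2}{4S}\le\Big(1-\frac{30\log2}{4}\Big)\frac hS<-\frac{4h}{S}.
\end{equation}

\smallskip\noindent\emph{Step 4: a lower bound.}
Since $|\xi_L|\le R$, the coset $\xi_LK_o$ takes at most $e^b\gamma(R)\le e^{2h}$ values. Corollary~\ref{cor:absorb}(ii) therefore gives
\[
P_{2/S}(\xi_L)-p(2/S)\ge-\frac2S\,H(\xi_LK_o)\ge-\frac{4h}S .
\]
This contradicts \eqref{eq:upper}, and the proof is complete.
\end{proof}

\section{Cayley graphs, locally compact groups and commensurated subgroups}\label{sec:apps}

\subsection{Cayley graphs}

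\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
Let $\Gamma$ have slow growth, and let $N$ be a compact open normal subgroup of $\Aut(\Gamma)$ given by Theorem~\ref{thm:main}. The $N$-orbits have bounded diameter, so $\Gamma$ is quasi-isometric to the quotient graph $\Gamma/N$. This graph is connected and locally finite, and $\Lambda=\Aut(\Gamma)/N$ acts on it transitively with finite stabilisers. By the \v{S}varc--Milnor lemma, $\Lambda$ is finitely generated and quasi-isometric to $\Gamma$. In particular, $\Lambda$ and $\Gamma$ have equivalent growth functions.

Suppose that Conjecture~\ref{conj:gap} holds and that $\Gamma$ satisfies $\gamma\prec\exp(\sqrt n)$. Then $\Gamma$ has slow growth and $\Lambda$ is virtually nilpotent, so $\Gamma$ has polynomial growth. The converse follows by applying the statement about graphs to a Cayley graph and using Gromov's theorem.
\end{proof}

\begin{rem}
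Suppose that $\Gamma$ is a Cayley graph of a torsion-free group of slow growth. The $N$-orbit of the identity is a finite block for the regular action, so it is a finite subgroup, and hence a single vertex. Thus $N=1$, and the vertex stabilisers in $\Aut(\Gamma)$ are finite.
\end{rem}

\subsection{Locally compact groups}

We use the following standard consequence of the Gleason--Yamabe theorem and the existence of maximal compact subgroups (see \cite{MZ}). If $L$ is a locally compact group whose quotient by its identity component is compact, then $L$ has a largest compact normal subgroup, and the quotient by that subgroup is a Lie group.

\begin{proof}[Proof of Corollary~\ref{cor:lc}]
Let $L$ have slow growth, and let $Q$ be a compact symmetric generating neighbourhood of the identity. Let $\bar L=L/L^0$ be the quotient by the identity component, and let $\bar Q$ be the image of $Q$. By van Dantzig's theorem, $\bar L$ has a compact open subgroup $U$. Form a graph $\Gamma$ on $\bar L/U$ by joining distinct cosets $gU$ and $g'U$ when $g^{-1}g'\in U\bar QU$. This is a transitive graph.

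Choose $k$ with $U\bar QU\subseteq\bar Q^k$, and let $U'$ be the preimage of $U$ in $L$. Each left coset of $U'$ that meets $Q^{kn}$ contains a left translate of $Q\cap U'$ lying in $Q^{kn+1}$. Writing $\vol$ for a left Haar measure on $L$, we see that a ball of radius $n$ in $\Gamma$ has at most $\vol(Q^{kn+1})/\vol(Q\cap U')$ vertices. So $\Gamma$ has slow growth.

By Theorem~\ref{thm:main}, $\Aut(\Gamma)$ has a compact open normal subgroup. Its preimage $\bar N$ in $\bar L$ is open and normal. It is compact, because it has a finite orbit on $\bar L/U$. Let $N$ be the preimage of $\bar N$ in $L$, and let $W$ be the largest compact normal subgroup of $N$. Then $W$ is normal in $L$, and $N/W$ is an open Lie subgroup of $L/W$. Hence $L/W$ is a Lie group.

If $L$ is also totally disconnected and topologically simple, then $\bar N$ is either trivial or equal to $L$. In the first case $L$ is discrete. In the second it is profinite and topologically simple, hence finite, and again discrete. This proves the last statement.
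\end{proof}

\subsection{Commensurated subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
Let $\Lambda$ have slow growth, let $A$ be a finite symmetric generating set containing $1$, and let $B\le\Lambda$ be commensurated. Then $BAB=TB$ for some finite set $T$. Since $BTB=TB$, we have $(BAB)^n=T^nB$ for all $n\ge1$. Join distinct cosets $gB$ and $g'B$ when $g^{-1}g'\in BAB$. This makes $\Lambda/B$ a transitive graph whose balls of radius $n$ have at most $|T^n|$ vertices, so it has slow growth.

By Theorem~\ref{thm:main} and Lemma~\ref{lem:basic}(iii), there is a $\Lambda$-invariant partition of $\Lambda/B$ into finite blocks such that the group induced on the blocks has finite point stabilisers. Let $M\trianglelefteq\Lambda$ be the kernel of the action on the blocks. Then $B/(B\cap M)$ embeds in a point stabiliser, and $[M:M\cap B]$ is at most the size of a block. Hence $B$ is commensurate with $M$.

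If $B$ is infinite and of infinite index, then so is $M$, and $\Lambda$ is not just-infinite. A just-infinite group with such a subgroup therefore satisfies $\gamma\succeq\exp(\sqrt n)$.
\end{proof}

\end{document}
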